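\documentclass{amsart}
\usepackage{amssymb}

\title{Which projective schemes are multigraded Hilbert schemes?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diam}{diam}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\tA}{{\mathsf A}}
\newcommand{\tB}{{\mathsf B}}
\newcommand{\tC}{{\mathsf C}}
\newcommand{\tM}{{\mathsf M}}
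\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}

\begin{document}

\begin{abstract}
We determine which projective schemes over $\Z$ are multigraded
Hilbert schemes.  They are exactly the schemes that carry a torus
action with nondegenerate fixed points, and each of them is already a
Hilbert scheme of a weighted polynomial ring in four variables.  As
consequences, we characterize the smooth complex varieties that arise
from positive gradings, and the reduced projective schemes over $\Q$
that underlie multigraded Hilbert schemes.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

Haiman and Sturmfels \cite{HS} placed Grothendieck's Hilbert schemes,
Hilbert schemes of points and toric Hilbert schemes in a single
family, the multigraded Hilbert schemes.  Much of the later work on
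this family asks what its members can look like.  We answer that
question in the projective case.  We give an intrinsic condition on a
projective scheme which is necessary and sufficient for it to be
isomorphic to a multigraded Hilbert scheme, and we show that four
variables are always enough.

Let $S=k[x_1,\ldots,x_n]$ be graded by an abelian group $A$, with
homogeneous variables, and let $h\colon A\to\N$ be a function.  The
$R$-valued points of the \emph{multigraded Hilbert scheme} $H^h_S$ are
the homogeneous ideals $I\subseteq R\otimes S$ for which every
$(R\otimes S_a)/I_a$ is locally free of rank $h(a)$.  This scheme is
quasiprojective over $k$, and it is projective when the grading is
\emph{positive}, that is, when $S_0=k$ \cite[Theorem 1.1 and Corollary
1.2]{HS}.  Unless we say otherwise, the ground ring $k$ is $\Z$ or a
finite prime field.

An action of a split torus $T$ on a projective $k$-scheme $X$ is
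\emph{linear} if $X$ has a $T$-linearized ample line bundle.  We call
a linear action \emph{nondegenerate} if it has two properties:
\begin{itemize}
\item[(a)] the fixed scheme $X^T$ is a disjoint union of sections
$\Spec k\to X$; and
\item[(b)] the completion of $\OO_X$ along each of these sections has
an equivariant presentation
\begin{equation}\label{e:presentation}
k[[a_1,\ldots,a_s]]/\langle\rho_1,\ldots,\rho_r\rangle ,
\qquad \rho_j\in\langle a_1,\ldots,a_s\rangle^2,
\end{equation}
in which all the $a_i$ and $\rho_j$ are homogeneous of nonzero weight.
\end{itemize}

\begin{theorem}\label{t:main}
For a projective $k$-scheme $X$, the following are equivalent:
\begin{itemize}
\item[(i)] $X$ is isomorphic to a multigraded Hilbert scheme over $k$;
\item[(ii)] $X$ admits a nondegenerate torus action;
\item[(iii)] $X\cong H^h_S$, where $S=k[x_1,x_2,x_3,x_4]$ is
$\Z$-graded, the variables have positive degrees, and $h$ has finite
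support.
\end{itemize}
\end{theorem}

The isomorphism in (iii) is with the entire Hilbert scheme, including
its nilpotent structure.  Multigraded Hilbert schemes over an
arbitrary ring are obtained by base change from $\Z$ \cite[Lemma
3.14]{HS}, so the theorem describes the positively graded ones over
every ring.  Condition (b) is automatic for smooth schemes, and it has
no effect on the underlying reduced scheme.  This gives two simpler
statements.

\begin{corollary}\label{c:smooth}
A smooth complex projective variety is a multigraded Hilbert scheme
for some positive grading if and only if it is the complex fibre of a
smooth projective $\Z$-scheme having a linear torus action whose fixed
scheme is finite over~$\Z$.
\end{corollary}

\begin{corollary}\label{c:reduced}
A reduced projective $\Q$-scheme is the underlying reduced scheme of a
multigraded Hilbert scheme over $\Q$ if and only if it has a linear
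$\G_m$-action whose fixed scheme consists of finitely many reduced
rational points.  In that case four variables suffice.
\end{corollary}

In two variables every multigraded Hilbert scheme is smooth and
irreducible.  This was conjectured in \cite[Example 1.3]{HS} and
proved by Maclagan and Smith \cite{MS}.  In more variables, earlier
work exhibits particular kinds of bad behavior.  Santos \cite{San}
found disconnected toric Hilbert schemes, and Cid-Ruiz \cite{CR}
recently found disconnected multigraded Hilbert schemes in five
variables.  Every singularity of finite type over $\Z$ occurs, up to
smooth equivalence, on Grothendieck's Hilbert schemes (Vakil
\cite{V}) and on Hilbert schemes of graded ideals of finite colength
(Erman \cite{Er}).  Schmiermann \cite{Sch} proved the same for
torus-fixed loci in $\operatorname{Quot}$ schemes of $\A^4$, by
identifying their components with incidence schemes.  These
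universality theorems are local.  The closest global one that we know
is the theorem that every projective variety is a quiver Grassmannian
\cite{Hil,Rei}.  There the coefficients of the equations can be
written into the linear maps of a representation, whereas a
multigraded Hilbert scheme depends only on a grading and a list of
ranks.  Hering and Maclagan \cite{HM} showed that every positively
graded Hilbert scheme is isomorphic to one that parametrizes ideals of
finite colength.

We do not decide whether four can be lowered to three in
Theorem~\ref{t:main}, and we do not treat Hilbert schemes that fail to
be projective.

The proof is arranged in the following way.  Section~\ref{sec2}
introduces \emph{systems} of inclusions among subspaces of a Laurent
polynomial ring.  Its main result, Theorem~\ref{t:four}, says that the
solution scheme of any system is a Hilbert scheme in four variables.
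In Section~\ref{sec3} we show how to impose polynomial equations by
means of such inclusions.  The idea of doing arithmetic with
incidences goes back to von Staudt and Mn\"ev; see \cite{LV}.  The
difference here is that no open condition may be imposed, so every
auxiliary subspace has to be determined at every point of a projective
scheme.

The equations of Section~\ref{sec3} involve only line bundles, and
line bundles may have the same weights at two different fixed points.
Section~\ref{sec4} constructs vector bundles that tell all the fixed
points apart.  Theorem~\ref{t:main} is proved in Section~\ref{sec5}.
The two corollaries are proved in Section~\ref{sec6}, where we also
deduce that all singularities occur in four variables.

We close the introduction with some examples.

\begin{example}\label{ex:list}
The schemes in (a)--(d) are Hilbert schemes in four variables.
\begin{itemize}
\item[(a)] Every projective toric variety defined by a finite set of
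lattice points, normal or not.  The chart at a fixed point is the
spectrum of the algebra of a pointed monoid, and the minimal
generators of the monoid give a presentation \eqref{e:presentation}.
\item[(b)] Every reduced union of coordinate subspaces of a projective
space.  In particular, any number of connected components can occur.
\item[(c)] Every flag variety of a split reductive group, and every
Hilbert scheme of points on a smooth projective toric surface.
\item[(d)] Every Grothendieck Hilbert scheme of every $\P^n$, by
\cite[Lemma 4.1]{HS}, and every positively graded toric Hilbert scheme.
\end{itemize}
On the other hand, $\Spec\Z[a]/\langle 2a,a^2\rangle$ is not a
multigraded Hilbert scheme, although it has a $\G_m$-action whose
fixed scheme is one section.  The conormal module of its unique
section is not free, so there is no presentation
\eqref{e:presentation}.
\end{example}

\begin{example}\label{ex:two}
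Consider two lines $U=\langle u_0+u_1\tau\rangle$ and $U'=\langle
v_0+v_1\tau^2\rangle$ in the space of Laurent polynomials in $\tau$.
Ask for a plane containing $U$, $\tau^{-2}U'$ and $1$, and for a
second plane containing $\tau^{-1}U$, $U'$ and $1$.  This forces
$u_1v_0=u_0v_1=0$, and then both planes are determined.  The solution
scheme consists of two reduced points.  Theorem~\ref{t:four} converts
it into a disconnected Hilbert scheme.  The same mechanism controls
the fixed points in Section~\ref{sec5}.
\end{example}

\section{Systems of inclusions}
\label{sec2}

From now on $G=\G_m$.  A function $f$ has \emph{weight} $e$ if
$f(t\cdot x)=t^ef(x)$, and sections of equivariant sheaves are graded
in the corresponding way.  When $X^G$ is a disjoint union of sections,
we call these the \emph{fixed sections}.  For a fixed section $p$ we
write $\mm_p$ for its ideal and $\widehat\OO_{X,p}$ for the
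$\mm_p$-adic completion.  The restriction $\EE|_p$ of an equivariant
vector bundle is a graded free $k$-module.

For a finite set $B\subseteq\Z$, let $V_B\subseteq\Z[\tau,\tau^{-1}]$
be the span of the $\tau^b$ with $b\in B$.  Let $\Gr(d,B)$ be the
Grassmann scheme of rank $d$ direct summands of $V_B$, with $G$ acting
by $\tau^b\mapsto t^b\tau^b$.  A \emph{system} $\Sigma$ consists of
finitely many \emph{unknowns} $U_q$, each with a rank $d_q$ and a
finite \emph{support} $B_q$, where $d_q\le|B_q|$, together with
finitely many \emph{relations}
\[
\tau^eU_q\subseteq U_{q'}\qquad(e\in\Z).
\]
Its \emph{solution scheme} $H(\Sigma)$ is the closed $G$-stable
subscheme of $\prod_q\Gr(d_q,B_q)$ on which the relations hold.  It is
defined over $\Z$.

\begin{theorem}\label{t:four}
The solution scheme of any system is isomorphic to a multigraded
Hilbert scheme $H^h_S$, where $S=\Z[x_1,x_2,x_3,x_4]$ is $\Z$-graded,
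the variables have positive degrees, and $h$ has finite support.
\end{theorem}

Before the proof, we record the local structure of solution schemes.
The fixed scheme of $H(\Sigma)$ is a disjoint union of sections.  A
fixed section $\eta$ is a choice of $d_q$-element subsets
$U_q(\eta)\subseteq B_q$ such that $e+U_q(\eta)\subseteq U_{q'}(\eta)$
for each relation.  On the standard affine chart around $\eta$, an
unknown $U$ has the basis
\[
\tau^x+\sum_{b\notin U(\eta)}\gamma_U(x,b)\,\tau^b\qquad(x\in U(\eta)).
\]
The coordinate $\gamma_U(x,b)$ has weight $b-x\neq0$.  We set it equal
to zero when $b$ is outside the support of $U$.  To first order, a
relation $\tau^eU\subseteq U'$ gives
\begin{equation}\label{e:linear}
\gamma_U(x,b)\equiv\gamma_{U'}(x+e,b+e)\pmod{\mm_\eta^2}
\quad\text{for $x\in U(\eta)$, $b+e\notin U'(\eta)$}.
\end{equation}

We will often check statements only at the fixed sections.

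\begin{lemma}\label{l:fixed}
Let $X$ and $H$ be projective $k$-schemes with linear $G$-actions
whose fixed schemes are disjoint unions of sections.
\begin{itemize}
\item[(a)] Every nonempty closed stable subset of $X$ meets $X^G$.  If
it is finite over $k$, then it is contained in $X^G$.
\item[(b)] An equivariant morphism $X\to H$ is an isomorphism if it is
bijective on fixed sections and induces isomorphisms of the
completions along them.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows, in each geometric fibre, from Borel's fixed point
theorem and the connectedness of $G$.  In (b), the \'etale locus is
open and stable and contains $X^G$, so it is all of $X$.  Being
proper, the morphism is finite \'etale.  A geometric fibre over $H^G$
consists of fixed points, hence of one point.  So the degree is one
along $H^G$, and by (a) it is one everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:four}]
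\emph{Step 1: We may assume that all supports equal one interval
$[0,m]$.}  After a common translation, all supports lie in such an
interval.  Add unknowns $L_0,\ldots,L_m$ of rank one and support
$[0,m]$, with the relations $\tau^bL_0\subseteq L_b$.  The relation
for $b=m$ forces $L_0=V_{\{0\}}$, and then $L_b=V_{\{b\}}$.  For each
$q$, add an unknown of rank $|B_q|$ and support $[0,m]$ which contains
$U_q$ and all $L_b$ with $b\in B_q$.  It must equal $V_{B_q}$.  We can
now enlarge the support of $U_q$ to $[0,m]$ without changing the
solution scheme.

\emph{Step 2: We draw the system in $\Z^3$.}  Number the unknowns
$1,\ldots,n$ and the relations $1,\ldots,R$, and let $E$ bound the
absolute values of the exponents $e$.  Choose coprime integers
$c\ge2n+2$ and $N\ge2R+2$, and then a large integer $d$.  Put
\[
\lambda=(N,c,0),\qquad j_q=Ec+2q,\qquad i_r=EN+2r .
\]
The \emph{rail} of the unknown $U_q$ is the set of points
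\[
(i,j_q,0),\qquad 0\le i\le d-j_q-m(N+c).
\]
If relation $r$ reads $\tau^eU_q\subseteq U_{q'}$, then its
\emph{bridge} consists of the two \emph{feet} $(i_r,j_q-ec,1)$ and
$(i_r,j_{q'},1)$, together with the points $(i_r,j,2)$ for $j$ between
$j_q-ec$ and $j_{q'}$ inclusive.  Let $\Omega$ be the union of the
rails and bridges.  Assign the rank $d(s)=d_q$ to the points $s$ of
the rail of $U_q$, and the rank $d(s)=d_{q'}$ to the points of the
bridge just described.

Call two lattice points adjacent if they differ by a unit vector.
Each rail and each bridge is connected under adjacency.  Among the
$\Z\lambda$-translates of the rails, any two have second coordinates
differing by at least $2$.  Among the translates of the bridges, any
two have first coordinates differing by at least $2$.  Hence $\Omega$
injects into $\Z^3/\Z\lambda$, and the only adjacencies between
different pieces of $\Omega+\Z\lambda$ join a foot to the point below
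it.  Below the second foot of bridge $r$ is a point of the rail of
$U_{q'}$.  Below the first is $s-e\lambda$, where $s=(i_r+eN,j_q,0)$
lies on the rail of $U_q$.

\emph{Step 3: The grading and the Hilbert function.}  For $s=(i,j,l)$
put
\[
x^s=x_1^ix_2^jx_3^lx_4^{d-i-j-l},\qquad\text{and identify}\quad
\tau=x_1^Nx_2^cx_4^{-N-c},
\]
so that $x^{s+\lambda}=\tau x^s$.  The exponent vector of $\tau$ is
primitive.  We can therefore choose a $\Z$-grading with $\deg\tau=0$
in which two monomials of total degree at most $d+1$ have the same
degree only if their ratio is a power of $\tau$.  Add to it a large
multiple of the total degree.  This preserves the property just
stated, makes the degrees of the variables positive, and ensures that
no monomial of total degree at most $d+1$ has the same degree as one
of larger total degree.

For $s=(i,j,l)\in\Omega$, the component of $S$ containing $x^s$ is
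$x^sV_{B(s)}$, where
\[
B(s)=\{b:\ i+bN\ge0,\ \ j+bc\ge0,\ \ b(N+c)\le d-i-j-l\}.
\]
Since $d$ is large, every $B(s)$ contains $[0,m]$.  The intersection
of the sets $B(s)$ at the two ends of a rail is exactly $[0,m]$.
Define $h$ by prescribing the ranks of the ideal $I$ as follows.  In
the degrees of $x^s$ and of $x_4x^s$, for $s\in\Omega$, the rank is
$d(s)$.  In all other degrees that contain a monomial of total degree
at most $d$, the rank is zero.  In all remaining degrees $a$, we
require $I_a=S_a$.

\emph{Step 4: The two functors agree.}  Over any ring, consider a
graded direct summand $I$ with these ranks.  For $s\in\Omega+\Z\lambda$
write its component in the degree of $x^s$ as $x^sU_s$.  Then
$U_{s-\lambda}=\tau U_s$.  If $I$ is an ideal, then its component in
the degree of $x_4x^s$ is $x_4x^sU_s$, because nested summands of the
same rank are equal.  Given this, $I$ is an ideal if and only if
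$U_s\subseteq U_{s'}$ whenever $s,s'\in\Omega+\Z\lambda$ and $s'-s$ is
a standard basis vector.

These inclusions force $U_s$ to be constant along each rail and each
bridge.  The value $U_q$ on a rail can be any rank $d_q$ summand of
$V_{[0,m]}$.  The second foot of bridge $r$ says that the value on the
bridge is $U_{q'}$.  The first foot then says $\tau^eU_q\subseteq
U_{q'}$.  There are no other conditions, so $H^h_S\cong H(\Sigma)$.
\end{proof}

\section{Imposing polynomial equations}
\label{sec3}

Let $Y=H(\Sigma)$.  A closed subscheme $Z\subseteq Y$ is
\emph{definable} if there is a system $\Sigma'$, obtained from
$\Sigma$ by adding unknowns and relations, such that the projection
$H(\Sigma')\to Y$ is an isomorphism onto $Z$.  A subbundle of
$\OO_Y\otimes V_B$ is \emph{definable} if it is the value of an
unknown in such a system $\Sigma'$ with $Z=Y$.  Combining two
extensions of $\Sigma$ gives the fibre product over $Y$.  So finitely
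many definable subbundles can be used at once, and finite
intersections of definable subschemes are definable.

We are interested in the product of projective spaces
\[
Y=\prod_{i=1}^n\Gr(1,B_i),
\]
which is the solution scheme of a system without relations.  Its chart
$Y_\eta$ around a fixed section $\eta$ is an affine space whose
coordinates have nonzero weights.  Call a polynomial in these
coordinates \emph{tame} if it is homogeneous of nonzero weight, and
its linear part is zero, a coordinate, or a difference of two
coordinates.

\begin{theorem}\label{t:cut}
Let $X$ be a nonempty projective $k$-scheme with a $G$-action, and let
$\psi\colon X\to Y$ be an equivariant morphism.  Then $\psi$ factors
through a definable closed subscheme $Z\subseteq Y$ such that, for
every fixed section $\eta$ of $Y$:
\begin{itemize}
\item[(a)] if $\eta$ does not meet $\psi(X)$, then it does not meet
$Z$; and
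\item[(b)] every tame polynomial over $k$ that vanishes on
$\psi^{-1}(Y_\eta)$ also vanishes on $(Z\cap Y_\eta)_k$.
\end{itemize}
\end{theorem}

We need three lemmas.  If the coefficients of $f=\sum f_b\tau^b$ are
sections of a line bundle with no common zero, we say that $f$ is
\emph{nowhere zero}, and we write $\langle f\rangle$ for the line
subbundle that it spans.

\begin{lemma}\label{l:ops}
On any solution scheme, the constant bundles $V_B$ and the shifts
$\tau^eU$ of definable subbundles are definable.  So is any subbundle
that is a sum of definable subbundles, and any subbundle that is
contained in finitely many definable subbundles and equals their
intersection in every fibre.  In particular, let $f$ be nowhere zero.
\begin{itemize}
\item[(a)] \emph{Projection.}  If $f$ and $g$ have disjoint supports
and $\langle f+g\rangle$ is definable, then so is $\langle f\rangle$.
\item[(b)] \emph{Join.}  If $f$, $g$, $g'$ have disjoint supports and
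$\langle f+g\rangle$ and $\langle f+g'\rangle$ are definable, then so
is $\langle f+g+g'\rangle$.
\item[(c)] \emph{Product.}  If $\langle f\rangle\subseteq V_B$ and
$\langle f'\rangle\subseteq V_{B'}$ are definable, and addition is
injective on $B\times B'$, then $\langle ff'\rangle$ is definable.
\end{itemize}
\end{lemma}

\begin{proof}
The bundle $V_B$ is an unknown of rank $|B|$ and support $B$.  For
shifts, sums and intersections, add an unknown of the correct rank
with the evident relations, and use that nested summands of the same
rank are equal.  In the case of an intersection $U$ of bundles
$U_i\subseteq V_B$, note that $V_B/U\to\bigoplus V_B/U_i$ is injective
on fibres, and so remains injective after any base change.

Write $V_g$ for the constant bundle on the support of $g$.  The lines
in (a), (b) and (c) are respectively
\begin{gather*}
(\langle f+g\rangle+V_g)\cap V_f,\qquad
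(\langle f+g\rangle+V_{g'})\cap(\langle f+g'\rangle+V_g),\\
\Bigl(\sum_{b\in B}\tau^b\langle f'\rangle\Bigr)\cap
\Bigl(\sum_{b\in B'}\tau^b\langle f\rangle\Bigr).\qedhere
\end{gather*}
\end{proof}

To use (c), we need lines whose supports have large gaps.  The next
lemma supplies them.  We cannot obtain them by repeated products,
since already the product of a line with itself violates the
hypothesis of (c).  Instead we introduce lines of many degrees at once
and show that they determine one another.

\begin{lemma}\label{l:power}
Let $\langle\sum_{b\in B}\sigma_b\tau^b\rangle$ be the tautological
line on $P=\Gr(1,B)$.  For all large $D$, the line $\langle\sum_{b\in
B}\sigma_b^D\tau^{Db}\rangle$ is definable on $P$.
\end{lemma}

\begin{proof}
We may assume $\nu=|B|\ge2$.  Put $\delta=\diam B$.  A \emph{table} is
a set $\tM$ of monomials of one degree $D$ in the $\sigma_b$ which
have distinct weights and include all of $\Phi_D=\{\sigma_b^D:b\in
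B\}$.  It defines the line $\langle\sum_{\mu\in\tM}\mu\tau^{\wt\mu}
\rangle$ on $P$.  The set of products $\Phi_D\Phi_{D'}$ is a table if
$D>\delta D'$.

\emph{Step 1: The system.}  Choose $t_1>\delta$ and $t_{a+1}>\delta
t_a$ for $1\le a<\nu$.  We use the table $\Phi_1$, and the tables
$\Phi_D$ and $\Phi_D\Phi_1$ for $t_1\le D\le2t_\nu$.  In addition, for
every pair $t<M$ in $\{t_1,\ldots,t_\nu\}$ and all $j\neq l$ in $B$,
we put $g_i=\sigma_j^M\sigma_l^i$ and use the tables $\Phi_M\Phi_t$ and
\begin{align*}
\tA_i&=\Phi_{M+i}\cup\{g_i\} &&(1\le i\le t),\\
\tB_i&=\Phi_{M+i+1}\cup\sigma_l\Phi_{M+i},\qquad
\tC_i=\tB_i\cup\{g_{i+1}\} &&(1\le i<t).
\end{align*}
They satisfy
\[
\tA_1\subseteq\Phi_M\Phi_1,\quad \tA_t\subseteq\Phi_M\Phi_t,\quad
\tB_i\subseteq\Phi_{M+i}\Phi_1,\quad
\tB_i,\ \sigma_l\tA_i,\ \tA_{i+1}\subseteq\tC_i .
\]
The weights in $\tA_i$ are distinct because $0<|i(l-j)|<M$.  Those in
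$\tC_i$ are distinct because any two of its monomials lie together in
$\tB_i$, $\sigma_l\tA_i$ or $\tA_{i+1}$.

Take an unknown line for each of these tables $\tM$, with support
$\wt(\tM)$.  Whenever $g\tM'\subseteq\tM$ for a monomial $g$, possibly
$g=1$, require the line of $\tM$ to lie in the direct sum of
$\tau^{\wt g}$ times the line of $\tM'$ and the constant bundle
$V_{\wt(\tM\setminus g\tM')}$.  By Lemma~\ref{l:ops}, these conditions
define the solution scheme $H$ of a system.  The lines on $P$ defined
by the tables give a section of the projection $H\to P$ to the unknown
of $\Phi_1$.  We claim that this projection is an isomorphism.

Fix a fixed section of $H$.  It \emph{picks} one monomial from each
table.  If $g\tM'\subseteq\tM$ and the pick of $\tM$ lies in $g\tM'$,
then it is $g$ times the pick of $\tM'$.  In particular, the pick of
$\Phi_D\Phi_{D'}$ is the product of the picks of the factors.  Write
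the pick of $\Phi_D$ as $\sigma_{c(D)}^D$, and put $u=c(1)$.  On the
chart of the fixed section, let $y_\tM(\mu)$ be the coordinates of the
line of $\tM$, scaled so that the pick has coordinate $1$.  If $\mu_0$
is the pick of $\tM'$, the relation for $g\tM'\subseteq\tM$ reads
\begin{equation}\label{e:block}
y_\tM(g\mu)=y_\tM(g\mu_0)\,y_{\tM'}(\mu)\qquad(\mu\in\tM').
\end{equation}

\emph{Step 2: We have $c(D)=u$ for $t_\nu\le D\le2t_\nu$.}  The
inclusion $\Phi_{D+1}\subseteq\Phi_D\Phi_1$ shows that $c(D)=u$
implies $c(D+1)=u$, for $t_1\le D<2t_\nu$.  So it is enough to find
one $a$ with $c(t_a)=u$.  If there is none, then by the pigeonhole
principle $c(t)=c(M)=j\neq u$ for some pair $t<M$.  Use the tables
attached to this $t$, $M$, $j$ and to $l=u$.

The table $\Phi_M\Phi_1$ picks $g_1$, hence so does $\tA_1$.  Suppose
that $\tA_i$ picks $g_i$, with $i<t$.  The pick of $\Phi_{M+i}\Phi_1$
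lies in $\sigma_l\Phi_{M+i}$, so it is also the pick of $\tB_i$.  It
cannot be the pick of $\tC_i$, since it lies in $\sigma_l\tA_i$ and
differs from $\sigma_lg_i$.  Therefore $\tC_i$ picks $g_{i+1}$, and so
does $\tA_{i+1}$.  By induction $\tA_t$ picks $g_t$.  But
$\Phi_M\Phi_t$ picks $\sigma_j^{M+t}\in\tA_t$, a contradiction.

\emph{Step 3: The line of $\Phi_1$ determines all the others.}  Put
$a_b=y_{\Phi_1}(\sigma_b)$, so $a_u=1$.  Consider any $t,M,j,l$ such
that $c(D)=u$ for $M\le D\le M+t$.  We show by induction that $\tA_i$,
$\tB_i$ and $\tC_i$ pick powers of $\sigma_u$, and that
\begin{equation}\label{e:chain}
y_{\tA_i}(g_i)=y_{\Phi_M}(\sigma_j^M)\,a_l^i .
\end{equation}
The assertions about $\tA_1$ and $\tB_i$ follow from their inclusions
in product tables.  If $\tA_i$ does not pick $g_i$, then $\tC_i$ does
not pick $g_{i+1}$, so it has the same pick as $\tB_i$.  Hence
$y_{\tC_i}(\sigma_l\sigma_u^{M+i})=a_l$.  Now \eqref{e:block} gives
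$y_{\tA_{i+1}}(g_{i+1})=y_{\tC_i}(g_{i+1})=a_l\,y_{\tA_i}(g_i)$, which
completes the induction.

By Step 2, this applies to $t=t_1$, $M=t_\nu$, $j=u$ and every $l\neq
u$.  As $\tA_t$ does not pick $\sigma_u^M\sigma_l^t$, neither does
$\Phi_M\Phi_t$.  So $c(t_1)=u$, and \eqref{e:block} and
\eqref{e:chain} give $y_{\Phi_t}(\sigma_l^t)=a_l^t$.  It follows that
$c(D)=u$ for all $D$, and the previous paragraph applies to all
$t,M,j,l$.  Thus every table picks a power of $\sigma_u$.  By
\eqref{e:block}, the coordinates of the tables $\Phi_D\Phi_1$ and
$\Phi_{D+1}$ are polynomials in the $a_b$, by induction on $D$.  The
same then holds for all the remaining tables.

So $H$ has one fixed section over each fixed section of $P$, and its
chart maps to the corresponding chart of $P$ by a closed embedding
that has a section.  By Lemma~\ref{l:fixed}, $H\cong P$.  The line of
$\Phi_{t_1}$ is therefore definable.  Products and projections give
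the lines of $\Phi_D$ for all $D\ge t_1$.
\end{proof}

Return to $Y=\prod\Gr(1,B_i)$, with tautological lines $\langle\sum_b
z_{i,b}\tau^b\rangle$.  Its fixed sections are the tuples
$\xi\in\prod B_i$.  Choose positive integers $K_i$ for which the
numbers $w_\xi=\sum K_i\xi_i$ are distinct, and put
\[
s_\xi=\prod_iz_{i,\xi_i}^{K_i},\qquad
f_D=\sum_\xi s_\xi^D\,\tau^{Dw_\xi}
   =\prod_i\Bigl(\sum_{b\in B_i}z_{i,b}^{DK_i}\tau^{DK_ib}\Bigr).
\]
By Lemmas~\ref{l:ops} and \ref{l:power}, $\langle f_D\rangle$ is
definable for all large $D$.

Fix one fixed section $\eta$.  After shifting the supports we may
assume $\eta=(0,\ldots,0)$.  Write $s=s_\eta$, so that $Y_\eta$ is the
locus $s\neq0$.  Let $u$ be a polynomial over $\Z$ on $Y_\eta$ that is
homogeneous of weight $e\neq0$.  For large $D$, the section $s^Du$
extends to $Y$, and we have the line
\[
[u]_D=\langle f_D+s^Du\,\tau^e\rangle .
\]
Call $u$ \emph{computable} if $[u]_D$ is definable for all large $D$.
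The zero polynomial is computable, with any nonzero weight.

If $v$ is computable of weight $e$, then for $D\gg D'\gg0$ the line
\begin{equation}\label{e:spread}
\langle\, f_{D+D'}+s^{D'}v\,\tau^ef_D\,\rangle
\end{equation}
is definable, since it is a projection of the product of $\langle
f_D\rangle$ and $[v]_{D'}$.  Here and below, $D\gg D'\gg0$ means that
we first fix a large $D'$ and then let $D$ be any sufficiently large
integer.  In this range, the supports of $f_{D+D'}$ and of finitely
many given shifts $\tau^ef_D$, with distinct $e\neq0$, are pairwise
disjoint.

\begin{lemma}\label{l:computable}
A homogeneous polynomial of nonzero weight is computable if its linear
part is zero or a coordinate.
\end{lemma}

\begin{proof}
First consider a coordinate $z_{i,b}/z_{i,0}$.  In the product formula
for $f_D$, lower the exponent $DK_i$ of the $i$-th factor to $DK_i-1$.
Multiply the result by the $i$-th tautological line.  This product is
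definable for large $D$, and $[z_{i,b}/z_{i,0}]_D$ is a projection of
it.

Next, let $u$ and $v$ be computable of weights $e_u$ and $e_v$, with
$e=e_u+e_v\neq0$.  Let $r$ have weight $e$, and put $r'=r+uv$.  We
claim that $r$ is computable if and only if $r'$ is.  For $D\gg
D'\gg0$ put
\[
t=\tau^{e_v}f_D+s^Du\,\tau^e,\qquad
m=f_{D+D'}+s^{D'}v\,\tau^{e_v}f_D+s^{D+D'}r'\tau^e .
\]
The three summands of $m$ have disjoint supports.  The line $\langle
t\rangle=\tau^{e_v}[u]_D$ is definable, and $m-s^{D'}v\,t$ spans
$[r]_{D+D'}$.  If $r$ is computable, then $\langle m\rangle$ is
definable, because it is the fibrewise intersection of
$[r]_{D+D'}+\langle t\rangle$ with the sum of $V_{\{e\}}$ and the line
\eqref{e:spread} for $v$.  Its projection $[r']_{D+D'}$ is then
definable.  If $r'$ is computable, then $\langle m\rangle$ is
definable as a join.  In that case $[r]_{D+D'}$ is the fibrewise
intersection of $\langle m\rangle+\langle t\rangle$ with the constant
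bundle on $\{(D+D')w_\xi\}_\xi\cup\{e\}$.  This proves the claim.

A monomial of degree at least two and weight $e\neq0$ involves a
coordinate whose weight differs from $e$.  So it is the product of a
coordinate and a monomial of nonzero weight.  By the claim and
induction on the degree, it is computable.  By the claim again, adding
it to or subtracting it from a computable polynomial of weight $e$
gives a computable polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cut}]
We treat one $\eta$ at a time and intersect the results.  Let $J$ be
the ideal of polynomials over $k$ that vanish on $\psi^{-1}(Y_\eta)$.
If $u\in J$, then $s^Du$ vanishes on $X$ for large $D$.

For (b), choose finitely many tame elements of $J$ that generate the
same ideal as all the tame elements.  By Lemma~\ref{l:computable},
each is the image of a difference $u-u'$ of computable polynomials of
the same weight.  The relation $[u]_D\subseteq[u']_D$ defines the zero
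scheme of $s^D(u-u')$, and $\psi$ factors through it for large $D$.

For (a), let $a_1,a_2,\ldots$ be the coordinates on $Y_\eta$.  Choose
powers $u_i=a_i^{N_i}$ whose weights $e_i$ are distinct, and larger in
absolute value than the weight of any coordinate.  If $\eta$ does not
meet $\psi(X)$, then $J$ and the $u_i$ generate the unit ideal.  So
there are polynomials $v_i$ over $\Z$, of weight $-e_i$, such that
$1-\sum u_iv_i$ maps into $J$.  The $v_i$ have no linear terms, so the
$u_i$ and $v_i$ are computable.  For $D\gg D'\gg0$ put
\[
t_i=\tau^{e_i}f_D+s^Dv_i,\qquad
m=f_{D+D'}+\sum_is^{D'}u_i\,\tau^{e_i}f_D,
\]
and $B'=\{(D+D')w_\xi:\xi\neq\eta\}$.  The line $\langle m\rangle$ is
a join of lines \eqref{e:spread}.  The sum $W=V_{B'}+\sum\langle
t_i\rangle$ is a definable subbundle, and none of its fibres contains
$\tau^0$.  We have
\[
m\equiv s^{D+D'}\Bigl(1-\sum_iu_iv_i\Bigr)\tau^0\pmod W .
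\]
So the relation $\langle m\rangle\subseteq W$ defines the zero scheme
of $s^{D+D'}(1-\sum u_iv_i)$.  This scheme is disjoint from $\eta$,
and $\psi$ factors through it.
\end{proof}

\section{Vector bundles that separate fixed points}
\label{sec4}

On a solution scheme, different fixed sections are distinguished by
the weights of the tautological bundles, and these weights have
multiplicity one.  In this section we construct such bundles on an
abstract scheme.

Let $X$ be a nonempty projective $k$-scheme with a linear $G$-action
whose fixed scheme is a disjoint union of sections, and let $F$ be the
set of these sections.  Choose a linearized ample line bundle $\LL$
for which $H^0(X,\LL)\to H^0(X^G,\LL)$ is surjective.  Let $w_p$ be
the weight of $\LL|_p$.  Choose a section $s_p$ of weight $w_p$ that
generates $\LL|_p$ and vanishes on the other fixed sections, and put
\[
\sigma_w=\sum_{w_p=w}s_p\qquad(w\in\Z).
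\]
By Lemma~\ref{l:fixed}, the $\sigma_w$ have no common zero.

\begin{proposition}\label{p:bundle}
For every $N\ge1$ there is an equivariant vector bundle $\EE$ on $X$,
of constant rank at least $3$, such that all weights of
$\bigoplus_{p\in F}\EE|_p$ have multiplicity one and are divisible by
$N$.  The same holds for $\EE\otimes\LL^D$ for all large multiples $D$
of $N$.
\end{proposition}

The building block is the construction of spinor bundles on quadrics
\cite{Ott}, in the form of a Koszul matrix factorization \cite{BGS}.
What we need to arrange is the choice of exponents.

\begin{proof}
Fix $p\in F$.  We first construct a bundle $\EE_p$ of constant rank at
least $3$ with two properties.  At each fixed section its weights are
distinct and divisible by $N$.  If $q\neq p$ and $w_q=w_p$, then
$\EE_p|_p$ and $\EE_p|_q$ have no weight in common.  For this purpose
we may change the linearization of $\LL$ so that $w_p=0$.

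\emph{Step 1: A quadratic identity.}  Let $v_1,\ldots,v_m$ be distinct
nonzero integers that include all nonzero $w_q$, with $m\ge3$.  Choose
$K>\max_{q,j}|w_q-v_j|$ and put $n_j=NK^j$.  The common zero locus of
the $\sigma_{v_j}$ is closed in $X$ and lies in the affine open set
$\sigma_0\neq0$.  So it is finite over $k$, and it is contained in
$X^G$ as a set.  Hence $s_p(\sigma_0-s_p)$ lies in the radical of the
ideal generated by the $\sigma_{v_j}$ in $\bigoplus_dH^0(X,\LL^d)$.
For a large multiple $M$ of $N$ we obtain an identity
\[
\sum_{j=0}^mf_jg_j=0,\qquad f_0=s_p^M,\quad g_0=(\sigma_0-s_p)^M,\quad
f_j=\sigma_{v_j}^{n_j}\ \ (j\ge1),
\]
with homogeneous sections $g_j$.  We take $M>\sum_jn_j|w_q-v_j|$ for
all $q$.  The $f_j$ and $g_j$ have no common zero.

\emph{Step 2: The bundle.}  Put $\NN=\LL_0=\LL^M$.  For $j\ge1$, let
$\LL_j$ be $\LL^{n_j}$ with its weights shifted by $-n_jv_j$.  Put
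$\FF=\bigoplus_{j=0}^m\LL_j\otimes\NN^{-1}$.  Then $f=(f_j)$ and
$g=(g_j)$ are invariant sections of $\FF\otimes\NN$ and
$\FF^\vee\otimes\NN$.  Exterior multiplication by $f$ plus contraction
with $g$ is an odd equivariant map
\[
\partial\colon\textstyle\bigwedge\FF\to\bigwedge\FF\otimes\NN,
\qquad\partial^2=0 .
\]
Let $\EE_p=\bigwedge^{\mathrm{even}}\FF/\ker\partial$.  Where $f_j$ or
$g_j$ is a unit, contraction or exterior multiplication with the
$j$-th basis vector gives a contracting homotopy.  So the periodic
complex defined by $\partial$ is locally split exact, and $\EE_p$ is a
vector bundle.  The ranks of $\partial$ on the even and odd parts add
up to $2^m$.  If $f_j$ is a unit, then $\partial$ is fibrewise
injective on the span of the wedge products that omit the index $j$.
If $g_j$ is a unit, the same holds for those that contain $j$.  So
both ranks equal $2^{m-1}\ge4$.

\emph{Step 3: The weights.}  The weights of $\FF|_q$ are $\beta_0=0$
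and
\[
\beta_j=n_j(w_q-v_j)-Mw_q\qquad(1\le j\le m).
\]
So the weights of $\bigwedge^{\mathrm{even}}\FF|_q$ are the sums
$\sum_{j\in J}\beta_j$, one for each $J\subseteq\{1,\ldots,m\}$.  We
claim that they are distinct.  Suppose $\sum_{j\ge1}\epsilon_j\beta_j=0$
with $\epsilon_j\in\{0,\pm1\}$.  By the choice of $M$, both
$w_q\sum\epsilon_j$ and $\sum\epsilon_jn_j(w_q-v_j)$ vanish.  By the
choice of $K$, every $\epsilon_j(w_q-v_j)$ vanishes.  This leaves at
most one index $j$, with $v_j=w_q\neq0$, and $w_q\sum\epsilon_j=0$
shows that $\epsilon_j=0$ for it too.  Thus the quotient $\EE_p|_q$
has distinct weights, all divisible by $N$.

Now suppose $w_q=0$.  For $j\ge1$, the restrictions of $f_j$ and $g_j$
to $q$ are invariant elements of modules of nonzero weight, so they
vanish.  If $q=p$, then $f_0$ is a unit on $q$ and $g_0$ vanishes.  In
this case the weights of $\EE_p|_q$ are the sums over the sets $J$ of
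even size.  If $q\neq p$, then $g_0$ is a unit and $f_0$ vanishes, and
we get the sums over the sets of odd size.  This proves the second
property.

\emph{Step 4: Conclusion.}  Construct the bundles $\EE_p$ one after
another.  Each time, replace $N$ by a multiple of $N$ that exceeds
twice the sum of the largest absolute values of the weights of the
earlier bundles.  Then a weight of $\bigotimes_p\EE_p$ at a fixed
section determines its summand in each factor.  So the tensor product
has distinct weights at each fixed section, and disjoint sets of
weights at any two fixed sections with the same $w_p$.  Twisting by
$\LL^D$, for any large multiple $D$ of $N$, separates the fixed
sections with different $w_p$.
\end{proof}

\section{Characterizing multigraded Hilbert schemes}
\label{sec5}

We now prove Theorem~\ref{t:main}.  The implication from (iii) to (i)
is trivial, and the next proposition gives the implication from (i) to
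(ii).  Its first-order part is the description of cotangent spaces by
arrows, due to Haiman \cite{Hai} for points in the plane; see also
\cite{Hui}.

\begin{proposition}\label{p:necessary}
Let $k$ be $\Z$ or a field.  If $H^h_S$ is projective over $k$, then
the action of the torus $T=\G_m^n$ that scales the variables is
nondegenerate.
\end{proposition}

\begin{proof}
The construction in \cite[\S\S2--3]{HS} embeds $H^h_S$ equivariantly
in a Grassmann scheme of the span of finitely many monomials.  So the
action is linear.  The fixed scheme of this Grassmann scheme is a
disjoint union of sections.  If one of them meets $H^h_S$, then a
point of the intersection is a monomial ideal with Hilbert function
$h$.  That ideal is defined over $k$, so the whole section lies in
$H^h_S$.  This proves (a).

Let $I_0$ be such a monomial ideal.  Its standard monomials remain a
basis of the quotient in any infinitesimal deformation.  So a
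deformation is given by coefficients $\gamma^u_b$ with
$u\equiv\sum_b\gamma^u_b\,b$, for monomials $u\in I_0$ and $b\notin
I_0$ of the same degree.  The condition that these define an ideal is
\begin{equation}\label{e:chart}
\gamma^{x_iu}_b=\gamma^u_{b/x_i}+
\sum_{b'\notin I_0,\ x_ib'\in I_0}\gamma^u_{b'}\,\gamma^{x_ib'}_b ,
\end{equation}
where the sum is finite and $\gamma^u_{b/x_i}=0$ if $x_i$ does not
divide $b$.  The weight of $\gamma^u_b$ is nonzero because $u\neq b$.
Equation \eqref{e:chart} has the weight of $\gamma^{x_iu}_b$, which is
nonzero too.

It remains to eliminate the linear terms.  Form a graph whose vertices
are the $\gamma^u_b$ and $0$, with an edge joining the two linear
terms of each equation.  Choose a root in every connected component,
taking $0$ in its own component.  The nonzero roots form a basis of
the conormal module of the section, so there are finitely many, say
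$a_1,\ldots,a_s$.  For each vertex that is not a root, choose an edge
leading one step closer to its root.  The chosen equations determine
all the $\gamma^u_b$ uniquely as homogeneous power series in the $a_i$
without constant term.  This follows by induction on the order of
approximation and, for a given order, on the distance to the root.
The linear term of each series is its root.  After substitution, the
remaining equations become homogeneous series of nonzero weight in
$\langle a_1,\ldots,a_s\rangle^2$.  Finitely many of them generate the
ideal of relations, which proves (b).
\end{proof}

By Theorem~\ref{t:four}, the implication from (ii) to (iii) comes down
to the following statement.

\begin{theorem}\label{t:system}
If a projective $k$-scheme $X$ has a nondegenerate torus action, then
$X\cong H(\Sigma)_k$ for some system $\Sigma$.
\end{theorem}

\begin{proof}
The empty scheme is defined by the relation $V_{\{0\}}\subseteq
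V_{\{1\}}$, so assume $X\neq\emptyset$.  A general one-parameter
subgroup has the same fixed scheme as the torus, and keeps the
finitely many weights in the presentations \eqref{e:presentation}
nonzero.  So we may assume that the torus is $G$.  We use the notation
$F$, $\LL$, $w_p$, $\sigma_w$ of Section~\ref{sec4}.  A \emph{class}
is a nonempty set of the form $C=\{p\in F:w_p=w\}$, and we write
$w=w_C$.

Let $a_{p,1},\ldots,a_{p,s(p)}$ be the generators in the presentation
of $\widehat\OO_{X,p}$, and let $\alpha_{p,i}$ be their weights.
Choose an integer $\alpha\ge1$ that bounds all $|\alpha_{p,i}|$, and
an integer $\kappa$ that is at least $|F|$ and at least every $s(p)$.
Let $X_p$ be the first-order neighborhood of $p$, defined by
$\mm_p^2$.  By Serre vanishing, any homogeneous section of an
equivariant bundle over $\bigsqcup_pX_p$ extends to a homogeneous
global section, once the bundle has been twisted by a high power of
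$\LL$.

\emph{Step 1: Subbundles $U_1,\ldots,U_\kappa$.}  We construct
$U_i\subseteq\OO_X\otimes V_{B_i}$ by induction on $i$.  Choose
$N_i>2\alpha$ such that $N_i>\alpha+\diam B_{i'}$ for all $i'<i$.  Let
$\EE$ be a bundle as in Proposition~\ref{p:bundle} for $N=N_i$,
twisted enough that sections extend.  Write $U_i(p)$ for the set of
weights of $\EE|_p$.  These sets are pairwise disjoint subsets of
$N_i\Z$ of the same size $d_i\ge3$.  \emph{Mark} one element $x_{i,p}$
of each $U_i(p)$.  Choose a homogeneous basis $(\varepsilon_x)_{x\in
U_i(p)}$ of $\EE$ on each $X_p$.

For $x\in U_i(p)$, choose a global section $e_x$ of weight $x$ that
restricts to $\varepsilon_x$ on $X_p$.  If $i\le s(p)$, also choose a
global section $e_b$ of weight $b=x_{i,p}+\alpha_{p,i}$ that restricts
to $a_{p,i}\varepsilon_{x_{i,p}}$ on $X_p$.  We require all these
sections to vanish on $X_q$ for $q\neq p$.  Their weights are distinct
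and form a set $B_i$.  They generate $\EE$ along $X^G$, hence
everywhere.  Let $U_i$ be the image of
\[
\EE^\vee\to\OO_X\otimes V_{B_i},\qquad
\phi\mapsto\sum_b\phi(e_b)\tau^b .
\]
It defines an equivariant morphism $X\to\Gr(d_i,B_i)$.  On $X_p$ it
has the basis $(\tau^x)_{x\in U_i(p)}$, with one exception: if $x$ is
marked and $i\le s(p)$, then $\tau^x$ is replaced by
$\tau^x(1+a_{p,i}\tau^{\alpha_{p,i}})$.

If $i\neq i'$, and $x\in U_i(p)$ and $x'\in U_{i'}(q)$ are not both
marked, then
\begin{equation}\label{e:disjoint}
(B_i-x)\cap(B_{i'}-x')=\{0\}.
\end{equation}
To see this, say $i>i'$.  The elements of $B_i-x$ are within $\alpha$
of $N_i\Z$, and those of $B_{i'}-x'$ have absolute value less than
$N_i-\alpha$.  So a common element lies in $[-\alpha,\alpha]$.  But
$B_i-x$ has a nonzero element in this interval only if $x$ is marked,
and likewise for $x'$.

\emph{Step 2: Sums and lines.}  A \emph{selection} for a class $C$
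consists of distinct indices $i_p\in\{1,\ldots,\kappa\}$ and elements
$x_p\in U_{i_p}(p)$, for $p\in C$, such that at most one $x_p$ is
marked.  Fix a large integer $D\ge2$.  For each selection put
\[
W=V_{B'}+\sum_{p\in C}\tau^{-x_p}U_{i_p},\qquad
B'=\{D(w_q-w_C):q\in F\setminus C\}.
\]
As $D$ is large, $B'$ is disjoint from the sets $B_{i_p}-x_p$.  By
\eqref{e:disjoint}, these sets meet each other only in $0$.  Moreover,
$0\in U_{i_p}(q)-x_p$ only for $q=p$.  So the sum is fibrewise direct
along $X^G$, hence everywhere, and $W$ is a subbundle.  We take its
support to be the union of $B'$ and the sets $B_{i_p}-x_p$.

Give $\tau$ the weight $-1$, and shift the linearization of $\LL^D$ so
that $\sigma_{w_C}^D$ is invariant.  For $p\in C$, choose an invariant
section $t_p$ of $\tau^{-x_p}U_{i_p}\otimes\LL^D$ as follows.  On
$X_p$ it is $\sigma_{w_C}^D\tau^{-x_p}$ times the basis vector of
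$U_{i_p}$ indexed by $x_p$, and on every other $X_q$ it is zero.  Put
\[
\ell=\Bigl\langle\ \sum_{p\in C}t_p+
\sum_{w\neq w_C}\sigma_w^D\,\tau^{D(w-w_C)}\Bigr\rangle\subseteq W .
\]
The generator is nowhere zero along $X^G$, so $\ell$ is a line
subbundle.  We give it the same support as $W$.  Its first-order
behavior is
\begin{equation}\label{e:jets}
\ell|_{X_q}=
\begin{cases}
\langle 1+a_{q,i}\tau^{\alpha_{q,i}}\rangle
   &\text{if $q\in C$, $x_q$ is marked, and $i=i_q\le s(q)$},\\
\langle\tau^{D(w_q-w_C)}\rangle&\text{otherwise}.
\end{cases}
\end{equation}

\emph{Step 3: The system.}  The lines $\ell$, for all classes and all
selections, define an equivariant morphism $\psi$ from $X$ to a
product $Y$ of projective spaces.  It is finite, because
$\ell^\vee\cong\LL^D$ is ample.  By \eqref{e:jets}, two fixed sections
of $X$ have the same image if and only if they belong to the same
class.  Write $\eta_C$ for the image of the class $C$.  By
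Lemma~\ref{l:fixed}, the $\eta_C$ are the only fixed sections of $Y$
that meet $\psi(X)$, and $\psi^{-1}(\eta_C)=\bigcup_{p\in C}p$ as a
set.

Let $Z\subseteq Y$ be given by Theorem~\ref{t:cut}.  To a system that
defines $Z$, add unknowns for the $U_i$ and for the bundles $V_{B'}$
and $W$ of all selections, with the relations
\[
V_{B'}\subseteq W,\qquad \tau^{-x_p}U_{i_p}\subseteq W,\qquad
\ell\subseteq W .
\]
Call this system $\Sigma$, and put $H=H(\Sigma)_k$.  The bundles we
have constructed give an equivariant morphism $X\to H$, which is
injective on fixed sections.  We verify the hypotheses of
Lemma~\ref{l:fixed}(b).

\emph{Step 4: Every fixed section $\eta$ of $H$ comes from $X$.}  By
Theorem~\ref{t:cut}(a), $\eta$ lies over some $\eta_C$.  We claim that
for every selection for $C$,
\begin{equation}\label{e:clause}
x_p\in U_{i_p}(\eta)\quad\text{for at least one $p\in C$}.
\end{equation}
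Otherwise the sets $B'$ and $U_{i_p}(\eta)-x_p$ avoid $0$, so they are
pairwise disjoint by \eqref{e:disjoint}.  By counting, they fill up
$W(\eta)$.  This contradicts $\ell(\eta)=\{0\}\subseteq W(\eta)$.

Say that an index $i$ \emph{fits} $p\in C$ if $U_i(\eta)$ contains all
unmarked elements of $U_i(p)$.  Since $2(d_i-1)>d_i$, an index fits at
most one $p$.  Form the bipartite graph that joins each $p\in C$ to
the indices that do not fit it.  A matching covering $C$ would give a
selection violating \eqref{e:clause}.  By Hall's marriage theorem,
some subset $C'\subseteq C$ has fewer than $|C'|$ neighbors.  If
$|C'|\ge2$, then all $\kappa\ge|C|$ indices are neighbors of $C'$.  So
$C'=\{p\}$, and every index fits $p$.

Given $i$, take a selection with $i_p=i$ and $x_p=x_{i,p}$, in which
$x_q$ is unmarked and outside $U_{i_q}(\eta)$ for all $q\neq p$.  This
is possible because no index fits $q$.  By \eqref{e:clause},
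$U_i(\eta)$ also contains the marked element $x_{i,p}$.  So
$U_i(\eta)=U_i(p)$ for all $i$.  These sets determine all the
$W(\eta)$, and hence $\eta$ is the image of $p$.

\emph{Step 5: The equations of $\psi(X)$.}  Fix a class $C$.  Let
$k[c]$ be the coordinate ring of the chart of $Y_k$ at $\eta_C$, let
$\cc$ be the ideal generated by the coordinates, and let $J$ be the
ideal of polynomials that vanish on the preimage of the chart.  Since
$\psi$ is finite, completion gives a homomorphism
\[
\theta\colon k[[c]]\to\prod_{q\in C}\widehat\OO_{X,q}
\]
whose kernel is the closure $\widehat J$ of $J$.  By \eqref{e:jets},
the image of each coordinate in $\bigoplus_{q\in C}\mm_q/\mm_q^2$ is
either zero or one of the basis elements $a_{q,i}$.  Each $a_{q,i}$
occurs.  Indeed, fix a selection for $C$ with $i_q=i$ and $x_q$
marked, and take the coordinate
\[
c_{q,i}=\gamma_\ell(0,\alpha_{q,i})
\]
of its line.  For $r\ge1$, the monomials of degree $r$ in the
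$c_{q,i}$ therefore generate $\bigoplus_q\mm_q^r/\mm_q^{r+1}$.  By
completeness,
\begin{equation}\label{e:onto}
\theta(\widehat\cc^{\,r})=\prod_{q\in C}\widehat\mm_q^{\,r}
\qquad(r\ge1).
\end{equation}

For each coordinate $c$, it follows that $c$ or some difference
$c-c_{q,i}$ lies in $J+\cc^2$.  Taking a homogeneous component, we see
that it is the linear part of a tame element of $J$.  Fix $p\in C$,
and let $\nn$ be the ideal of the corresponding fixed section of $H$.
By Theorem~\ref{t:cut}(b), every coordinate $c$ is congruent on $H$,
modulo $\nn^2$, to zero or to some $c_{q,i}$.

\emph{Step 6: The elements $c_{p,1},\ldots,c_{p,s(p)}$ generate
$\nn/\nn^2$.}  This module is generated by the coordinates of the
lines $\ell$, of the $U_i$, and of the sums $W$.  By
\eqref{e:linear}, those of the $W$ can be omitted.  Also by
\eqref{e:linear}, for any selection for $C$ and any $b\notin W(p)$,
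\begin{equation}\label{e:transfer}
\gamma_\ell(0,b)\equiv\gamma_W(0,b)\equiv
\gamma_{U_{i_p}}(x_p,x_p+b)\pmod{\nn^2}.
\end{equation}
Consider a coordinate $\gamma_{U_i}(x,x+b)$, where $x\in U_i(p)$ and
$x+b\in B_i\setminus U_i(p)$.  Choose a selection with $i_p=i$ and
$x_p=x$ in which the other $x_q$ are unmarked.  Then $b\notin W(p)$ by
\eqref{e:disjoint}.  So \eqref{e:transfer} allows us to omit the
coordinates of the $U_i$ as well.  By Step 5, the $c_{q,i}$ with $q\in
C$ generate $\nn/\nn^2$.

Now let $q\neq p$.  Take the selection that defines $c_{q,i}$, and put
$b=\alpha_{q,i}$.  This is a nonzero element of $B_i-x_q$.  By
\eqref{e:disjoint}, it lies in the support of no other summand of $W$.
It is not in $U_i(p)-x_q$ either, since it is not divisible by $N_i$.
Thus $b\notin W(p)$ and $x_p+b\notin B_{i_p}$.  So the right side of
\eqref{e:transfer} is zero, and $c_{q,i}\in\nn^2$.

\emph{Step 7: The map $\widehat\OO_{H,p}\to\widehat\OO_{X,p}$ is an
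isomorphism.}  By \eqref{e:onto}, there are homogeneous series $\tilde
a_i\in c_{p,i}+\widehat\cc^{\,2}$ such that $\theta(\tilde a_i)$ is
$a_{p,i}$ in the factor $p$ and zero in the other factors.  Let $\rho$
be one of the relations in the presentation \eqref{e:presentation} of
$\widehat\OO_{X,p}$.  Then $\rho(\tilde a)$ lies in $\widehat
J\cap\widehat\cc^{\,2}$, and it is homogeneous of nonzero weight.  So
it is a limit of elements of $J\cap\cc^2$ of that same weight.  Such
elements are tame, and they vanish on $H$ by Theorem~\ref{t:cut}(b).
Hence $\rho(\tilde a)=0$ in $\widehat\OO_{H,p}$.

It follows that $a_{p,i}\mapsto\tilde a_i$ defines a homomorphism
$\widehat\OO_{X,p}\to\widehat\OO_{H,p}$.  It is surjective by Step 6,
and it is a right inverse to $\widehat\OO_{H,p}\to\widehat\OO_{X,p}$.
So both maps are isomorphisms, and Lemma~\ref{l:fixed}(b) gives
$X\cong H$.
\end{proof}

This completes the proof of Theorem~\ref{t:main}.

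\section{Smooth and reduced Hilbert schemes}
\label{sec6}

In this last section we derive the corollaries stated in the
introduction.

\subsection{Smooth varieties}

\begin{proof}[Proof of Corollary~\ref{c:smooth}]
Let $H$ be a positively graded Hilbert scheme over $\Z$ such that
$H_\C$ is smooth.  By Proposition~\ref{p:necessary}, it has a
presentation \eqref{e:presentation} along each fixed section.  The
$\rho_j$ have no linear terms, so smoothness forces them to vanish
over $\C$, and hence over $\Z$.  Thus $H$ is smooth over $\Z$ along
its fixed scheme.  The smooth locus is open and stable, so it is all
of $H$.

Conversely, let $X$ be smooth and projective over $\Z$, with a linear
action of a torus $T$ such that $X^T$ is finite over $\Z$.  The fixed
scheme is smooth \cite[Proposition A.8.10]{CGP}, hence finite \'etale
over $\Z$.  By Minkowski's theorem, it is a disjoint union of
sections.  The completion along such a section $p$ is a power series
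ring in homogeneous variables.  Their weights are nonzero, because the
weight zero part of $\mm_p/\mm_p^2$ is the conormal module of $p$ in
$X^T$.  So the action is nondegenerate, and Theorem~\ref{t:main}
applies.
\end{proof}

\subsection{Reduced schemes}

Condition (b) in the definition of nondegeneracy can always be
achieved by adding nilpotents along the fixed scheme.

\begin{proposition}\label{p:thicken}
Let $X$ be a projective $k$-scheme with a linear $G$-action whose
fixed scheme is a disjoint union of sections.  Then $X$ is a closed
subscheme of a multigraded Hilbert scheme in four variables, defined
by a nilpotent ideal supported on $X^G$.
\end{proposition}

\begin{proof}
With $s_p$ as in Section~\ref{sec4}, the affine open sets $\Spec
A_p=\{s_p\neq0\}$ cover $X$, and each meets $X^G$ only in $p$.  The
quotient of $A_p$ by the ideal generated by its elements of nonzero
weight is $k$.  So $A_p=k[b_1,\ldots,b_m]/J$, where the $b_i$ have
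nonzero weights and $J\subseteq\langle b_1,\ldots,b_m\rangle$.

Let $J'$ be the ideal generated by the homogeneous elements of nonzero
weight in $J\cap\langle b_1,\ldots,b_m\rangle^2$.  If $f\in J$ is
homogeneous, then one of $b_if$ and $b_i^2f$ has nonzero weight.  So
$b_i^2J\subseteq J'$ for all $i$.  Hence $J/J'$ is nilpotent and
supported on $p$.

The schemes $\Spec k[b_1,\ldots,b_m]/J'$ agree with $X$ away from the
fixed sections, so they glue to a nilpotent thickening $X'$ of $X$.
The transition functions $s_p/s_q$ extend $\LL$ to a linearized line
bundle on $X'$.  Properness and ampleness are insensitive to nilpotent
thickenings.  So $X'$ is projective, and its $G$-action is
nondegenerate by construction.  Now apply Theorem~\ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:reduced}]
The condition is necessary by Proposition~\ref{p:necessary}, after
restricting to a general one-parameter subgroup.  For the converse, by
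Proposition~\ref{p:thicken}, it is enough to find a model of $X$ over
$\Z$ whose fixed scheme is a disjoint union of sections.

Embed $X$ in a projective space over $\Q$, with coordinates $z_i$ of
weights $w_i$, so that every fixed point $p$ is a coordinate point.
Let $z_p$ be the coordinate that is nonzero there.  Fix a weight $w$.
The subscheme of $X$ on which the $z_i$ with $w_i\neq w$ vanish is a
reduced set of such points.  Take $M$ large, and let $\mu$ be a
monomial of degree $M$ in the coordinates of weight $w$, other than
the powers $z_p^M$.  Then $X$ satisfies an equation
\[
\mu=\sum_\nu c_\nu\,\nu\qquad(c_\nu\in\Q),
\]
in which each monomial $\nu$ has degree $M$ and weight $Mw$, and
involves a coordinate whose weight is not $w$.

Let $Q(\nu)$ be the sum of the squares of the weights of the factors
of $\nu$.  By strict convexity, $Q(\nu)>Q(\mu)$.  The substitution
$z_i=N^{w_i^2}z_i'$ multiplies $c_\nu$ by $N^{Q(\nu)-Q(\mu)}$.  For
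sufficiently divisible $N$, all these equations, for all $w$, acquire
integer coefficients.  They then hold on the closure of $X$ in the
projective space over $\Z$ with coordinates $z_i'$.  So all the
monomials $\mu$ vanish on the fixed scheme of this closure, which is
therefore the disjoint union of the coordinate sections $p$.
\end{proof}

\subsection{Singularities and birational types}

Let $Y\subseteq\P^n_\Z$ be any closed subscheme.  Let $G$ act
diagonally on $(\P^1)^{n+1}\supseteq\A^{n+1}$, and let $X$ be the
union of the closure of the affine cone over $Y$ with the $2^{n+1}$
fixed sections.  Proposition~\ref{p:thicken} shows that the punctured
cone over $Y$, which is a $\G_m$-bundle on $Y$, is an open subscheme
of a multigraded Hilbert scheme in four variables.  So every
singularity of finite type over $\Z$ occurs on these Hilbert schemes,
up to a factor $\G_m$.  Likewise, if $Y$ is a projective variety over
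$\Q$, Corollary~\ref{c:reduced} applies to the closure of its cone.
It gives an irreducible Hilbert scheme in four variables whose
underlying variety is birational to $Y\times\P^1$.

\end{document}
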